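# Uniqueness and nondegeneracy of the magnetopolaron ground state for every magnetic field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the ground state of the Choquard–Pekar equation in $\mathbb R^3$ with a constant magnetic field is unique, up to magnetic translations and phases, and nondegenerate. This holds for every field strength and every frequency above the Landau threshold. The minimizer of the magnetic Pekar functional is likewise unique for every field and every mass. The proof is not perturbative. It combines a Ginibre-type correlation inequality with a sliding argument in the dilation parameter, and it applies to all Riesz interactions $|x|^{-s}$ with $0<s<2$.

## 1. Introduction

Write $x=(x_\perp,z)\in\mathbb R^2\times\mathbb R$, and let $(r,\theta)$ be the polar coordinates of $x_\perp$. Let $A=\frac b2(-x_2,x_1,0)$ and $w(x)=|x|^{-s}$ with $0<s<2$. The polaron corresponds to $s=1$. We study

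$$-(\nabla+iA)^2u+\lambda u=(w*|u|^2)\,u\quad\text{in }\mathbb R^3,\qquad \lambda>-|b|. \tag{1}$$

The spectrum of $-(\nabla+iA)^2$ is $[|b|,\infty)$, so this is the whole range of $\lambda$ in which the linear part is coercive. Put

$$T(u)=\int|(\nabla+iA)u|^2,\qquad D(f,g)=\iint f(x)w(x-y)g(y)\,dx\,dy,\qquad D(f)=D(f,f).$$

On $H^1_A=\{u\in L^2:T(u)<\infty\}$ define

$$J_\lambda(u)=\frac{T(u)+\lambda\|u\|_2^2}{D(|u|^2)^{1/2}}\quad(u\neq0),\qquad \mathcal E(u)=T(u)-\tfrac12D(|u|^2).$$

A *ground state* is a solution of (1) that minimizes $J_\lambda$. Equivalently, it minimizes the action on the Nehari manifold $T(u)+\lambda\|u\|_2^2=D(|u|^2)$. The least action is $e(b,\lambda)=\frac14(\inf J_\lambda)^2$. A *Pekar minimizer* of mass $M$ minimizes $\mathcal E$ subject to $\|u\|_2^2=M$. Both problems are invariant under constant phases and under the magnetic translations $\tau_au(x)=e^{-iA(a)\cdot x}u(x-a)$.

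### Previous results

For $b=0$ and $s=1$, uniqueness is due to Lieb [14] and nondegeneracy to Lenzmann [12]. Recent preprints [5, 10, 21] treat ranges of other Riesz kernels at $b=0$.

For $b\ne0$ and $s=1$ the following is known.

- Griesemer, Hantsch and Wellig [9] proved that Pekar minimizers exist. Frank and Geisinger [6] studied the energy in the strong-field limit.
- Guo, Wu and Yao [11] proved uniqueness, nondegeneracy and cylindrical symmetry of ground states for $\lambda=1$ and **sufficiently small** $|b|$. They perturb from $b=0$, following Bonheure, Nys and Van Schaftingen [2].
- Wu and Zhang [19] considered the Pekar functional with a transverse trap $\Omega r^2$. On real functions it coincides with $\mathcal E$ when $\Omega=b^2/4$. They proved uniqueness of the positive minimizer for **sufficiently small** and for **sufficiently large** $\Omega$.
- Wu and Zhang [20] also study axial symmetry and the strong-field behavior of magnetopolaron ground states. I have not been able to consult the full text of [20].

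### Results

**Theorem 1.** Let $0<s<2$, $b\in\mathbb R$ and $\lambda>-|b|$.

**(a) Uniqueness.** There is a positive Schwartz function $U=U_{b,\lambda}$, depending only on $r$ and $|z|$, such that the ground states of (1) are exactly the functions $e^{i\alpha}\tau_aU$ with $\alpha\in\mathbb R$, $a\in\mathbb R^3$. Moreover $\widehat U\ge0$, and $e^{|b|r^2/4}U$ is nonincreasing in $r$ and in $|z|$.

**(b) Nondegeneracy.** The solutions $v\in H^1_A$ of

$$-(\nabla+iA)^2v+\lambda v=(w*U^2)v+2U\,\big(w*(U\operatorname{Re}v)\big) \tag{2}$$

are exactly the real linear combinations of

$$iU,\qquad \partial_1U+\tfrac{ib}2x_2U,\qquad \partial_2U-\tfrac{ib}2x_1U,\qquad \partial_3U. \tag{3}$$

**(c) The Pekar problem.** The map $\lambda\mapsto\|U_{b,\lambda}\|_2^2$ is an increasing bijection from $(-|b|,\infty)$ onto $(0,\infty)$. The Pekar minimizers of mass $\|U_{b,\lambda}\|_2^2$ are exactly the ground states of (1). In particular, for every field and every mass the Pekar minimizer is unique up to magnetic translations and phases.

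**Corollary 2.** On $\{b\ne0,\ \lambda>-|b|\}$ the maps $(b,\lambda)\mapsto U_{b,\lambda}\in H^1$ and $(b,\lambda)\mapsto e(b,\lambda)$ are real analytic, and

$$\partial_\lambda\|U_{b,\lambda}\|_2^2>0,\qquad \partial_be(b,\lambda)=\frac b4\int r^2U_{b,\lambda}^2.$$

**What is new.** The new result is uniqueness and nondegeneracy with no smallness or largeness assumption on the field, the frequency or the mass. For $s=\lambda=1$, Theorem 1 removes the hypothesis $|b|<\varepsilon$ from Theorems 1.1 and 1.2 of [11]. It also gives uniqueness in the problem of [19] for every $\Omega>0$. Indeed, since $U$ is real, a positive minimizer of that problem is a Pekar minimizer, and positivity forces $a_\perp=0$.

I claim no priority for axial symmetry by itself, for the strong-field limit, or for the case $b=0$. None of the results listed above is used in the proofs. The theorem concerns ground states, not arbitrary positive solutions.

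**Method.** Section 3 reduces the problem to positive functions with nonnegative Fourier transform. It uses the level-set argument of Erdős [4] and the Fourier symmetrization of Lenzmann–Sok [13] and Bugiera–Lenzmann–Sok [3].

Section 4 is the core. The map from a potential to its ground state density is monotone for the pointwise order of Fourier transforms. This follows from Ginibre's duplication of variables [8]; see Fröhlich–Park [7] for Gaussian measures and Miyao [16] for Schrödinger operators. We use this monotonicity to compare one solution with all dilates of another, in the spirit of the sliding method [1].

Section 5 proves nondegeneracy by linearizing this comparison and by a sum-of-squares identity for the non-axisymmetric modes.

## 2. Linear preliminaries

Complex conjugation changes the sign of $b$, so we assume $b\ge0$ and put $\omega=b/2$.

We use $\hat f(k)=\int e^{-ik\cdot x}f\,dx$. Then $\hat w=c_s|k|^{s-3}$ with $c_s>0$, and

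$$D(f)=\int|\hat f|^2d\mu,\qquad d\mu=(2\pi)^{-3}\hat w(k)\,dk .$$

So $D$ is an inner product. With $p=12/(6-s)\in(2,3)$, the Hardy–Littlewood–Sobolev, Sobolev and diamagnetic inequalities give

$$D(|u|^2)\le C\|u\|_p^4\le C\|u\|_2^{4-s}\,T(u)^{s/2}. \tag{4}$$

Let $H_\omega=-\Delta+\omega^2r^2$, whose spectrum is $[b,\infty)$. Let $X$ be the space of real functions in $H^1_A$. On $X$ we have $T(f)=\langle f,H_\omega f\rangle$. The identity

$$\|H_\omega f\|_2^2=\|\Delta f\|_2^2+\omega^4\|r^2f\|_2^2+2\omega^2\|r\nabla f\|_2^2-4\omega^2\|f\|_2^2$$

shows that the domain of $H_\omega$ embeds continuously in $H^2$.

Let $\Phi$ be real, continuous and vanishing at infinity. We say that $\Phi$ *binds* (for $H_\omega$) if

$$\Lambda(\Phi):=\inf\operatorname{spec}(H_\omega-\Phi)<b.$$

By standard theory [17, Ch. XIII], $\Lambda(\Phi)$ is then a simple isolated eigenvalue with a strictly positive normalized eigenfunction $\psi_\Phi$. This eigenfunction lies in $W^{2,q}_{\rm loc}$ for all $q<\infty$, and $e^{\epsilon|x|}\psi_\Phi\in L^2$ for some $\epsilon>0$.

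We call a function *$r$-decreasing* if it depends only on $(r,z)$ and is nonincreasing in $r$.

**Lemma 3.**

(i) If $0\ne f\in H^1$ is real and $c>0$, then $c\,w*f^2$ binds. Also, $\inf\{\mathcal E(u):\|u\|_2^2=M\}<bM$ for every $M>0$.

(ii) If $\Phi$ binds and is $r$-decreasing, then $e^{\omega r^2/2}\psi_\Phi$ is $r$-decreasing.

*Proof.* (i) We have $f^2\in L^1\cap L^3$ and $w\in L^{3/2}+L^{4/s}$. Hence $\Phi=c\,w*f^2$ is continuous and vanishes at infinity. Also $\Phi\ge c'(1+|x|)^{-s}$ with $c'>0$.

For $L\ge1$, let $f_L$ be the $L^2$-normalized multiple of $e^{-\omega r^2/2-|x|^2/L^2}$. Then $\int|x|^2f_L^2\le\frac34L^2$, so at least a quarter of the mass lies in $|x|\le L$. Thus $\int\Phi f_L^2$ and $D(f_L^2)$ are at least $c''L^{-s}$, while

$$T(f_L)-b=4L^{-4}\int|x|^2f_L^2\le3L^{-2}.$$

Since $s<2$, both claims follow by taking $L$ large.

(ii) Consider the closed cone of functions $e^{-\omega r^2/2}h\in L^2$ with $h\ge0$ and $h$ $r$-decreasing. Multiplication by $e^{t\Phi}$ preserves it. Mehler's formula reads

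$$e^{-tH_\omega}(e^{-\omega r^2/2}h)=e^{-bt}e^{-\omega r^2/2}\,(\gamma_t*h)(e^{-2\omega t}x_\perp,z),$$

where $\gamma_t$ is a centered axisymmetric Gaussian. A planar convolution of nonnegative radial nonincreasing functions is radial nonincreasing. So $e^{-tH_\omega}$ preserves the cone too, and by the Trotter formula so does $e^{-t(H_\omega-\Phi)}$. For $f\neq0$ in the cone, $e^{-t(H_\omega-\Phi-\Lambda(\Phi))}f$ converges to a positive multiple of $\psi_\Phi$ as $t\to\infty$. ∎

Let $\mathcal W$ be the Banach algebra of real functions with $\|\Phi\|_{\mathcal W}:=(2\pi)^{-3}\|\hat\Phi\|_1<\infty$. In three dimensions, $\|\Phi\|_\infty\le\|\Phi\|_{\mathcal W}\le C\|\Phi\|_{H^2}$.

**Lemma 4.** If $\Phi\in\mathcal W$ binds, there are $\epsilon_0,C_0>0$ such that every $\Phi'\in\mathcal W$ with $\|\Phi'-\Phi\|_{\mathcal W}\le\epsilon_0$ binds and satisfies

$$\|\psi_{\Phi'}^2-\psi_\Phi^2\|_{\mathcal W}\le C_0\|\Phi'-\Phi\|_{\mathcal W}.$$

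*Proof.* Perturbation theory for a simple isolated eigenvalue gives

$$|\Lambda(\Phi')-\Lambda(\Phi)|+\|\psi_{\Phi'}-\psi_\Phi\|_2\le C\|\Phi'-\Phi\|_\infty .$$

Subtracting the eigenvalue equations gives the same bound for $\|H_\omega(\psi_{\Phi'}-\psi_\Phi)\|_2$. It therefore holds for the $H^2$ norm and the $\mathcal W$ norm of $\psi_{\Phi'}-\psi_\Phi$. Now use that $\mathcal W$ is an algebra. ∎

## 3. Reduction to positive and positive definite functions

For $u\in H^1_A$, let $u^*(\cdot,z)$ be the symmetric decreasing rearrangement of $|u(\cdot,z)|$ in $\mathbb R^2$. Then $u^*\in H^1$, $\|u^*\|_2=\|u\|_2$, and $u\mapsto u^*$ is an $L^2$ contraction. Moreover

$$D(|u|^2)\le D((u^*)^2),\quad\text{with equality only if $|u|$ is a translate of }u^*. \tag{5}$$

To see this, apply the Riesz inequality and its strict form [15, Theorems 3.7 and 3.9] to each pair of slices $z\ne z'$. The kernel $(|x_\perp|^2+(z-z')^2)^{-s/2}$ is strictly decreasing in $|x_\perp|$. So equality forces almost every pair of nonzero slices to be symmetric decreasing about a common center. That center is then independent of the slice.

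**Proposition 5.** If $\Phi$ binds and is $r$-decreasing, then for all $u\in H^1_A$,

$$T(u)\ge\int\big(\Phi+\Lambda(\Phi)\big)(u^*)^2 .$$

*Proof.* By density we may assume $u\in C_c^\infty$. Then $q=u^*$ is Lipschitz and compactly supported.

*Step 1: a planar inequality, following [4].* Fix $z$. Let $f=|u(\cdot,z)|$ and $\mathcal D=(\partial_1+iA_1)-i(\partial_2+iA_2)$. In this step gradients are taken in $\mathbb R^2$. Integration by parts gives

$$\int_{\mathbb R^2}|(\nabla+iA)u|^2=\int_{\mathbb R^2}\big(b|u|^2+|\mathcal Du|^2\big).$$

On $\{f>0\}$ put $j=\operatorname{Im}(\nabla u/u)+(A_1,A_2)$ and $N=(j_2,-j_1)$. There we have $\operatorname{div}N=b$ and $|\mathcal Du|=|\nabla f+fN|$.

By Sard's theorem almost every $t\in(0,\max f)$ is a regular value. For such $t$ let $S(t)=|\{f>t\}|$ and $I(t)=\int_{f=t}|\nabla f|$. By the divergence theorem, the outward flux of $\nabla f+fN$ through $\{f=t\}$ equals $btS-I$. The coarea formula and the Cauchy–Schwarz inequality give

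$$\int_{\mathbb R^2}|\mathcal Du|^2\ge\int_0^{\max f}\frac{(I-btS)_+^2}{I}\,dt .$$

Let $I^*(t)=\int_{q=t}|\nabla q|$. The Pólya–Szegő inequality for the truncations $\min\{(f-t_1)_+,t_2-t_1\}$ gives $\int_{t_1}^{t_2}I^*\le\int_{t_1}^{t_2}I$. Hence $I^*\le I$ almost everywhere. The integrand above is nondecreasing in $I$, so we may replace $I$ by $I^*$.

For almost every $t$, the set $\{q=t\}$ is a circle of radius $r_t$, with $S=\pi r_t^2$ and $I^*=-2\pi r_t\,q_r(r_t)>0$. The function $(-q_r-\omega rq)_+$ vanishes where $q_r=0$. So the coarea formula for $q$ yields

$$\int_{\mathbb R^2}|\mathcal Du|^2\ge\int_{\mathbb R^2}(-q_r-\omega rq)_+^2 .$$

*Step 2: comparison with $\psi_\Phi$.* The contraction property, applied to difference quotients in $z$, gives $\|q_z\|_2\le\|u_z\|_2$. Therefore

$$T(u)\ge\int bq^2+(-q_r-\omega rq)_+^2+q_z^2 .$$

Let $F=-\nabla\log\psi_\Phi-\omega r\,e_r=\beta e_r+\gamma e_z$. By Lemma 3(ii), $\beta\ge0$. Hence

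$$(-q_r-\omega rq)_+^2\ge2\beta q(-q_r-\omega rq)-\beta^2q^2,\qquad q_z^2\ge-2\gamma qq_z-\gamma^2q^2 .$$

Adding these and integrating by parts,

$$T(u)\ge\int\big(b+\operatorname{div}F-2\omega r\beta-|F|^2\big)q^2=\int\Big(-\frac{\Delta\psi_\Phi}{\psi_\Phi}+\omega^2r^2\Big)q^2 .$$

The last bracket equals $\Phi+\Lambda(\Phi)$. ∎

**Definition.** A *profile* with parameters $(\omega,\lambda)$ is a positive Schwartz solution of

$$(H_\omega+\lambda)U=(w*U^2)U \tag{6}$$

such that $\widehat U$ is real analytic and nonnegative, and $e^{\omega r^2/2}U$ is $r$-decreasing.

A profile is even and axisymmetric, hence even in $z$. By analyticity $\widehat U>0$ almost everywhere, so

$$\widehat{U^2}=(2\pi)^{-3}\,\widehat U*\widehat U>0\quad\text{everywhere}. \tag{7}$$

For any positive solution $U\in X$ of (6), the potential $\Phi=w*U^2$ binds by Lemma 3. Since $U$ is not orthogonal to $\psi_\Phi$,

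$$U=\|U\|_2\,\psi_\Phi,\qquad \lambda=-\Lambda(\Phi)>-b. \tag{8}$$

Below, "minimizer" means a ground state or a Pekar minimizer.

**Proposition 6.** For each $\lambda>-b$, and for each $M>0$, there is a nonnegative minimizer that is a nonincreasing function of $r$ and $|z|$. Every minimizer has the form $e^{i\alpha}\tau_aU$, where $U$ is a profile.

*Proof.* *Step 1: improving a competitor.* Let $u\ne0$ have mass $M$. For $c>0$ put

$$q=u^*,\qquad \Phi=c\,w*q^2,\qquad g=\sqrt M\,\psi_\Phi.$$

The potential $\Phi$ binds. It is $r$-decreasing, being an integral of planar convolutions of radial nonincreasing functions. By Proposition 5,

$$T(g)-cD(q^2,g^2)=M\Lambda(\Phi)\le T(u)-cD(q^2).$$

Taking $c=1$ and using (5),

$$\mathcal E(g)+\tfrac12D(g^2-q^2)\le T(u)-\tfrac12D(q^2)\le\mathcal E(u). \tag{9}$$

Taking instead $c=(T(u)+\lambda M)/D(q^2)$,

$$J_\lambda(g)\le c\,\frac{D(q^2,g^2)}{D(g^2)^{1/2}}\le c\,D(q^2)^{1/2}\le J_\lambda(u). \tag{10}$$

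*Step 2: existence.* By Step 1 and Steiner symmetrization in $z$, each problem has a minimizing sequence of nonnegative functions $f_n\in X$ that are nonincreasing in $r$ and $|z|$. For $J_\lambda$ we normalize $D(f_n^2)=1$. The sequence is bounded in $X$, by $\lambda>-b$ in one case and by (4) in the other.

By monotonicity, $\int_Qf_n^2\le C/R$ for every unit lattice cube $Q$ at distance at least $R$ from the origin. Sum the inequality $\int_Qf^p\le C\|f\|_{L^2(Q)}^{p-2}\|f\|_{H^1(Q)}^2$ over these cubes. This shows that the $L^p$ tails are uniformly small. So along a subsequence, $f_n\to f$ weakly in $X$ and strongly in $L^p$, and $D(f_n^2)\to D(f^2)$.

In the first problem, $f$ minimizes $J_\lambda$, and a multiple of $f$ solves (1).

In the Pekar problem, put $\tilde{\mathcal E}=\mathcal E-b\|\cdot\|_2^2$. Its infimum $\kappa$ at mass $M$ is negative by Lemma 3. The form $T-b\|\cdot\|_2^2$ is nonnegative, hence weakly lower semicontinuous. So $\tilde{\mathcal E}(f)\le\kappa<0$. For $t>1$ we have $\tilde{\mathcal E}(tf)\le t^2\tilde{\mathcal E}(f)<\kappa$. Therefore $f$ has mass $M$ and is a minimizer.

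*Step 3: positivity.* Let $u$ be any minimizer. Equality holds throughout (9) or (10). This gives $g=q$ and equality in (5). After a magnetic translation, $|u|=g>0$, and then $T(u)=T(g)$.

By elliptic regularity $u\in C^1$, so $u=ge^{i\varphi}$ with $\varphi\in C^1(\mathbb R^3)$. The function $A\cdot\nabla\varphi=\omega\varphi_\theta$ has mean zero on circles around the axis. Hence

$$T(u)=T(g)+\int g^2|\nabla\varphi|^2,$$

and $\varphi$ is constant.

Thus $U=g$ is a positive solution of (6), where $\lambda$ is the Lagrange multiplier in the Pekar case. By Lemma 3(ii), $e^{\omega r^2/2}U$ is $r$-decreasing.

By (8), $U$ decays exponentially in $L^2$. Interior elliptic estimates give the same for its derivatives of order at most $2$. If this holds up to order $j\geq 2$, then $w*U^2$ has bounded derivatives up to order $j-1$, and interior estimates give the decay up to order $j+1$. So $U$ is Schwartz and $\widehat U$ is real analytic. In particular, every minimizer decays exponentially.

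*Step 4: Fourier positivity (cf. [3, 13]).* Define a real even function $V$ by $\widehat V=|\widehat U|$. Then

$$\|V\|_2=\|U\|_2,\qquad\|\nabla V\|_2=\|\nabla U\|_2,\qquad\|rV\|_2\le\|rU\|_2,\qquad\widehat{V^2}\ge|\widehat{U^2}|.$$

The third relation follows from $|\partial_j|\widehat U||\le|\partial_j\widehat U|$. By minimality, $T(V)=T(U)$ and $D(V^2)=D(U^2)$. So $V$ is also a minimizer, and $\widehat V$ is real analytic by Step 3. By continuity, $|\widehat U*\widehat U|=|\widehat U|*|\widehat U|$ everywhere.

Consequently, for each $k$ the function $\xi\mapsto\widehat U(\xi)\widehat U(k-\xi)$ has constant argument where it is nonzero. Since $\widehat U(0)>0$, near $0$ we can write $\widehat U=e^{i\vartheta}\widehat V$ with $\vartheta$ continuous and $\vartheta(0)=0$. Then $\vartheta(\xi)+\vartheta(k-\xi)=\vartheta(k)$ for small $\xi$ and $k$. Hence $\vartheta(k)=-a\cdot k$ for some $a\in\mathbb R^3$.

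By analyticity $\widehat U=e^{-ia\cdot k}\widehat V$ everywhere, that is, $U=V(\cdot-a)$. As $V$ is even, $a$ is the center of mass of $U^2$, so it lies on the $z$-axis. Therefore $V=U(\cdot+a)$ is a profile. ∎

## 4. Comparison in Fourier space and uniqueness

### 4.1 A correlation inequality

The next lemma is a version of Ginibre's inequality [8, 7, 16].

**Lemma 7.** Let $\omega_1\ge\omega_2\ge0$, and let $\Phi_1,\Phi_2\in\mathcal W$ satisfy $\hat\Phi_1\ge\hat\Phi_2\ge0$. Suppose that $\Phi_j$ binds for $H_{\omega_j}$, with positive normalized eigenfunction $\psi_j$. Then

$$\widehat{\psi_1^2}(k)\ge\widehat{\psi_2^2}(k)\qquad\text{for all }k\in\mathbb R^3.$$

*Proof.* The $\Phi_j$ are even, so the $\psi_j$ are even and both sides are real. For $x,y\in\mathbb R^3$ put

$$\xi=\frac{x-y}{\sqrt2},\qquad\eta=\frac{x+y}{\sqrt2},\qquad\Psi(x,y)=\psi_1(\xi)\psi_2(\eta).$$

This change of variables is orthogonal, and $|\xi_\perp|^2+|\eta_\perp|^2=|x_\perp|^2+|y_\perp|^2$. So $\Psi$ spans the lowest eigenspace of

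$$\mathbb H=H_{\omega_2}^{(x)}+H_{\omega_2}^{(y)}+(\omega_1^2-\omega_2^2)|\xi_\perp|^2-\Phi_1(\xi)-\Phi_2(\eta).$$

Let $\mathcal P\subset L^2(\mathbb R^6)$ be the closed convex cone of real kernels of positive semidefinite Hilbert–Schmidt operators on $L^2(\mathbb R^3)$. It is preserved by $G\mapsto BGB$ for every bounded real self-adjoint operator $B$. In particular it is preserved by $e^{-t(H^{(x)}_{\omega_2}+H^{(y)}_{\omega_2})}$, and by multiplication by $f(x)f(y)$ for bounded real $f$.

Put

$$\mathsf C_k=\cos\tfrac{k\cdot x}{\sqrt2}\,\cos\tfrac{k\cdot y}{\sqrt2},\qquad \mathsf S_k=\sin\tfrac{k\cdot x}{\sqrt2}\,\sin\tfrac{k\cdot y}{\sqrt2}.$$

Then $\cos k\cdot\xi=\mathsf C_k+\mathsf S_k$ and $\cos k\cdot\eta=\mathsf C_k-\mathsf S_k$. Hence

$$\Phi_1(\xi)+\Phi_2(\eta)=(2\pi)^{-3}\int\big[(\hat\Phi_1+\hat\Phi_2)\mathsf C_k+(\hat\Phi_1-\hat\Phi_2)\mathsf S_k\big]dk .$$

The coefficients are nonnegative and integrable. So multiplication by this function preserves $\mathcal P$, and so does multiplication by $e^{t(\Phi_1(\xi)+\Phi_2(\eta))}$ for $t>0$. The Gaussian $e^{-t(\omega_1^2-\omega_2^2)|\xi_\perp|^2}$ is an average of the functions $\cos k\cdot\xi$, so multiplication by it also preserves $\mathcal P$.

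By the Trotter formula, $e^{-t\mathbb H}$ preserves $\mathcal P$. Apply $e^{-t(\mathbb H-\inf\operatorname{spec}\mathbb H)}$ to $f(x)f(y)$, with $0<f\in L^2$, and let $t\to\infty$. This gives $\Psi\in\mathcal P$. Finally,

$$\widehat{\psi_1^2}(k)-\widehat{\psi_2^2}(k)=\iint\Psi^2\,(\cos k\cdot\xi-\cos k\cdot\eta)=2\langle\Psi,\mathsf S_k\Psi\rangle\ge0,$$

because the trace of a product of two positive semidefinite Hilbert–Schmidt operators is nonnegative. ∎

### 4.2 Sliding in the dilation parameter

**Theorem 8.** For $j=1,2$, let $U_j$ be a profile with parameters $(\omega_j,\lambda_j)$ and mass $M_j$. Put $n_j=\widehat{U_j^2}/M_j$. If $\omega_1\ge\omega_2$ and $M_1\ge M_2$, then

$$n_2(k)\le n_1(k/\sigma)\qquad\text{for all }k\in\mathbb R^3,\ \sigma\ge1 .$$

*Proof.* Let $\Phi_j=w*U_j^2$, so that $\hat\Phi_j=M_j\hat wn_j\in L^1$. For $\sigma\ge1$ put

$$\Phi^\sigma(x)=\sigma^2\Phi_1(\sigma x),\qquad n^\sigma(k)=n_1(k/\sigma).$$

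By (8) and scaling, $\Phi^\sigma$ binds for $H_{\sigma^2\omega_1}$, and the square of its normalized eigenfunction has Fourier transform $n^\sigma$. Moreover

$$\widehat{\Phi^\sigma}=\sigma^{2-s}M_1\,\hat w\,n^\sigma . \tag{11}$$

Let $\epsilon_0,C_0$ be the constants of Lemma 4 for $H_{\omega_2}-\Phi_2$. Choose $R$ so large that

$$M_2\int_{|k|>R}n_2\,d\mu\le\epsilon_0,\qquad C_0M_2\,c_sR^{s-3}\le\tfrac12 .$$

*Claim. If $\sigma\ge1$ and $n_2\le\sigma^{2-s}n^\sigma$ on $\{|k|\le R\}$, then $n_2\le n^\sigma$ on $\mathbb R^3$.*

Define $\Phi'\in\mathcal W$ by $\widehat{\Phi'}=\min\{\hat\Phi_2,\widehat{\Phi^\sigma}\}\ge0$. The difference

$$\hat\Phi_2-\widehat{\Phi'}=\hat w\,\big(M_2n_2-\sigma^{2-s}M_1n^\sigma\big)_+$$

vanishes for $|k|\le R$ and is at most $\hat\Phi_2$. Hence $\|\Phi_2-\Phi'\|_{\mathcal W}\le\epsilon_0$, and $\Phi'$ binds for $H_{\omega_2}$. Let $n'$ be the Fourier transform of $\psi_{\Phi'}^2$.

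Since $\sigma^2\omega_1\ge\omega_2$, Lemma 7 applied to $\Phi^\sigma$ and $\Phi'$ gives $n'\le n^\sigma$. As $n^\sigma>0$, it follows that $M_2n'\le\sigma^{2-s}M_1n^\sigma$. Therefore

$$0\le\hat\Phi_2-\widehat{\Phi'}\le M_2\,\hat w\,\mathbf 1_{\{|k|>R\}}\,|n_2-n'| .$$

Integrating and using Lemma 4,

$$\|\Phi_2-\Phi'\|_{\mathcal W}\le M_2c_sR^{s-3}\,C_0\|\Phi_2-\Phi'\|_{\mathcal W}\le\tfrac12\|\Phi_2-\Phi'\|_{\mathcal W}.$$

So $\Phi'=\Phi_2$, and $n_2=n'\le n^\sigma$. This proves the claim.

Now let $\Sigma=\{\sigma>1:n_2\le n^\sigma\text{ on }\mathbb R^3\}$.

- $\Sigma$ is closed in $(1,\infty)$, by continuity.
- $\Sigma$ contains all large $\sigma$. Indeed $n_2\le1$, and $n^\sigma\to1$ uniformly on $\{|k|\le R\}$, so the claim applies.
- $\Sigma$ is open. If $\sigma\in\Sigma$, then (7) and $\sigma^{2-s}>1$ give the strict inequality $n_2<\sigma^{2-s}n^\sigma$ on the compact ball $\{|k|\le R\}$. It persists for nearby $\sigma$, and the claim applies again.

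Thus $\Sigma=(1,\infty)$. The case $\sigma=1$ follows by continuity. ∎

### 4.3 Proof of Theorem 1(a) and (c)

Let $U_1,U_2$ be profiles with the same $\omega$.

If $M_1=M_2$, then Theorem 8 applies in both directions. It gives $n_1=n_2$, so $U_1=U_2$.

If $M_1>M_2$, then $M_1n_1>M_2n_2>0$. Use $U_2/\sqrt{M_2}$ as a trial function for $H_\omega-\Phi_1$. By (8),

$$-\lambda_1\le-\lambda_2-\int(M_1n_1-M_2n_2)\,n_2\,d\mu<-\lambda_2 .$$

So a profile is determined by its mass, it is also determined by $\lambda$, and the two parameters increase together.

By Proposition 6, every $\lambda>-b$ occurs, and its profile $U_{b,\lambda}$ generates all ground states. Every mass $M>0$ also occurs, with $\lambda>-b$ by (8), and its profile generates all Pekar minimizers.

Finally, the monotone ground state given by Proposition 6 is a translate of $U_{b,\lambda}$ with the same center of mass. So it equals $U_{b,\lambda}$, which gives monotonicity in $|z|$. ∎

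## 5. Nondegeneracy

Fix $U=U_{b,\lambda}$, and put $\rho=U^2$, $\Phi=w*\rho$ and

$$H=H_\omega+\lambda-\Phi,\qquad L_+f=Hf-2U\,\big(w*(Uf)\big).$$

By (8), $H\ge0$, and $0$ is a simple isolated eigenvalue with eigenfunction $U$. The functions (3) solve (2), as one sees by differentiating $e^{i\alpha}\tau_aU$.

Equation (2) is invariant under rotations about the $z$-axis. So it suffices to treat axisymmetric solutions, and solutions with mean zero in $\theta$.

If $v$ is axisymmetric, then $A\cdot\nabla v=0$. Its real and imaginary parts lie in $X$, and (2) becomes

$$L_+\operatorname{Re}v=0,\qquad H\operatorname{Im}v=0.$$

Thus $\operatorname{Im}v\in\mathbb RU$. The parts of $\operatorname{Re}v$ that are even and odd in $z$ both lie in $\ker L_+$. They are treated in Sections 5.1 and 5.2.

### 5.1 Even functions

**Proposition 9.** If $0\ne f\in X$, $f(-x)=f(x)$ and $\langle f,U\rangle=0$, then $\langle f,L_+f\rangle>0$.

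*Proof.* Let $\mathcal R$ be the inverse of $H$ on $U^\perp$, extended by $\mathcal RU=0$. It is bounded and nonnegative. For real continuous $\phi,\phi'$ of polynomial growth put

$$\chi(\phi,\phi')=2\langle\phi U,\mathcal R\,\phi'U\rangle,\qquad K(k,k')=\chi(\cos k\cdot x,\cos k'\cdot x).$$

The kernel $K$ is bounded, continuous and symmetric. For real even $h\in L^1(\mu)$ write $\phi_h(x)=\int h(k)\cos (k\cdot x)\,d\mu(k)$.

*Step 1: $K$ is nonnegative.* Let $\phi=e^{-\delta|x|^2}\cos k'\cdot x$, so that $\hat\phi\ge0$. First-order perturbation theory gives

$$\psi_{\Phi+\epsilon\phi}=\psi_\Phi+\epsilon\,\mathcal R\phi\psi_\Phi+O(\epsilon^2)\quad\text{in }L^2.$$

Apply Lemma 7 to $\Phi+\epsilon\phi$ and $\Phi$, divide by $\epsilon$, and let $\epsilon\downarrow0$. This gives $\chi(\cos k\cdot x,\phi)\ge0$. Letting $\delta\downarrow0$ gives $K\ge0$.

Next, $\chi(\cdot,1)=0$, and $r^2U=\lim_{t\to0}2t^{-2}(2-\cos tx_1-\cos tx_2)U$ in $L^2$. Hence

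$$\chi(\cos k\cdot x,r^2)\le0 . \tag{12}$$

*Step 2: a strict supersolution.* Let $Z=\frac32U+x\cdot\nabla U$, which is orthogonal to $U$. Differentiating at $\sigma=1$ the equation satisfied by $\sigma^{3/2}U(\sigma x)$ gives

$$HZ=(2\Phi+x\cdot\nabla\Phi-4\omega^2r^2-2\lambda)U .$$

Put

$$d(k)=\widehat{2UZ}(k)=\partial_\sigma\hat\rho(k/\sigma)\big|_{\sigma=1},\qquad \ell=(2-s)\hat\rho+d .$$

Theorem 8 with $U_1=U_2=U$ gives $d\ge0$. By (7), $\ell>d$ everywhere.

Differentiating (11) shows that $2\Phi+x\cdot\nabla\Phi=\phi_\ell$. Hence $Z=\mathcal R(\phi_\ell-4\omega^2r^2)U$. Pair this with $2U\cos k\cdot x$ and use (12):

$$\int K(k,k')\ell(k')\,d\mu(k')=\chi(\cos k\cdot x,\phi_\ell)\le d(k)<\ell(k). \tag{13}$$

*Step 3: the Schur test.* Let $h=\widehat{Uf}$. It is real, even, bounded and not identically zero. It lies in $L^1(\mu)$ because $Uf\in L^1\cap H^1$ and $s<2$. We have $\phi_h=w*(Uf)$.

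Use $K\geq 0$, (13), and

$$2|h(k)h(k')|\le h(k)^2\frac{\ell(k')}{\ell(k)}+h(k')^2\frac{\ell(k)}{\ell(k')}.$$

These give

$$\chi(\phi_h,\phi_h)=\iint K(k,k')h(k)h(k')\,d\mu\,d\mu\le\int h^2\,\frac d\ell\,d\mu<\int h^2d\mu=D(Uf).$$

Since $f\perp U$, the Cauchy–Schwarz inequality yields

$$D(Uf)^2=\langle f,\phi_hU\rangle^2\le\tfrac12\langle f,Hf\rangle\,\chi(\phi_h,\phi_h)<\tfrac12\langle f,Hf\rangle\,D(Uf).$$

Thus $\langle f,L_+f\rangle=\langle f,Hf\rangle-2D(Uf)>0$. ∎

Now let $f\in\ker L_+$ be even. Choose $t$ with $f-tU\perp U$. Then

$$\langle f-tU,L_+(f-tU)\rangle=-2t^2D(\rho)\le0.$$

Proposition 9 forces $f=tU$, and then $t=0$. So $L_+$ has no even kernel.

### 5.2 Functions odd in $z$

Here we use the usual Perron–Frobenius argument (cf. [12, 18]). Let $f\in X$ be odd in $z$. Expanding $J_\lambda(U+tf)$ to second order, the linear terms vanish by parity. Minimality of $U$ then gives $\langle f,L_+f\rangle\ge0$.

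With $\bar y=(y_1,y_2,-y_3)$,

$$D(Uf)=2\iint_{x_3,y_3>0}\big[w(x-y)-w(x-\bar y)\big](Uf)(x)\,(Uf)(y)\,dx\,dy,$$

and the bracket is strictly positive.

Suppose $L_+f=0$ and $f$ changes sign in $\{z>0\}$. Then $\tilde f=\operatorname{sgn}(z)|f|\in X$ is odd in $z$ and satisfies $\langle\tilde f,L_+\tilde f\rangle<0$, a contradiction. So the functional $f\mapsto\int_{z>0}Uf$ is injective on the odd kernel. That kernel is therefore spanned by $\partial_3U$.

### 5.3 Functions with mean zero in $\theta$

Put $P=-U_r$ and $E=-\Phi_r$. Since $e^{\omega r^2/2}U$ is $r$-decreasing,

$$P\ge\omega rU. \tag{14}$$

Differentiating $HU=0$ in $r$ gives

$$(H+r^{-2})P=(2\omega^2r+E)U\qquad(r>0). \tag{15}$$

Let $d\nu=r\,dr\,dz$. For distinct points $(r,z)$ and $(r',z')$ with $r,r'>0$, define

$$W(\vartheta)=\big(r^2+r'^2-2rr'\cos\vartheta+(z-z')^2\big)^{-s/2}.$$

For integers $m\ne0$ put

$$w_m=\int_0^{2\pi}W(\vartheta)\cos m\vartheta\,d\vartheta=2\int_0^\pi\big(-\partial_\vartheta W\big)\frac{\sin m\vartheta}{m}\,d\vartheta .$$

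On $(0,\pi)$ we have $-\partial_\vartheta W>0$, and $|\sin m\vartheta|<|m|\sin\vartheta$ for $|m|\ge2$. Hence

$$w_1=w_{-1}>0,\qquad|w_m|<w_1\quad(|m|\ge2). \tag{16}$$

Let primes denote evaluation at $(r',z')$. From $-\partial_1\Phi=w*(2UP\cos\theta)$ we get

$$E=2\int w_1\,U'P'\,d\nu'>0\qquad(r>0). \tag{17}$$

It follows that $P>0$ for $r>0$. Indeed, at a zero of $P\geq 0$ the left side of (15) would be nonpositive, while the right side is positive.

Let $\mathcal Q(v)=T(v)+\int(\lambda-\Phi)|v|^2$.

**Lemma 10.** If $v\in H^1_A$ has mean zero in $\theta$, then

$$\mathcal Q(v)\ge\int\frac{EU}{P}(\operatorname{Re}v)^2 .$$

*Proof.* The axis has capacity zero, and averaging in $\theta$ is bounded on $H^1_A$. By density and Fatou's lemma, we may assume that $v\in C_c^\infty(\{r>0\})$.

Write $v=P\eta+iU\zeta$ with $\eta,\zeta$ real. Since $A\cdot\nabla=\omega\partial_\theta$,

$$\mathcal Q(v)=\langle P\eta,HP\eta\rangle+\langle U\zeta,HU\zeta\rangle+4\omega\int UP\,\eta\,\zeta_\theta .$$

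Using (15) and $HU=0$, the quantity $G=\mathcal Q(v)-\int EUP\eta^2$ equals

$$\int P^2\Big(\eta_r^2+\eta_z^2+\frac{\eta_\theta^2-\eta^2}{r^2}\Big)+U^2|\nabla\zeta|^2+UP\big(2\omega^2r\eta^2+4\omega\eta\zeta_\theta\big).$$

We must show $G\ge0$. Wirtinger's inequality gives $\int_0^{2\pi}(\eta_\theta^2-\eta^2)\,d\theta\ge0$. So by (14) we get a lower bound on replacing $P^2$ by $\omega^2r^2U^2$ in the first term. Drop the $z$-derivatives and put $y=\omega r\eta$:

$$G\ge\int U^2\Big[\Big(y_r-\frac yr\Big)^2+\frac{y_\theta^2-y^2}{r^2}+\zeta_r^2+\frac{\zeta_\theta^2}{r^2}\Big]-\int\frac{(U^2)_r}{r}\,(y^2+2y\zeta_\theta).$$

Recall that $dx=r\,dr\,d\theta\,dz$. Integrating by parts in $r$ and then in $\theta$,

$$-\int\frac{(U^2)_r}{r}\,(y^2+2y\zeta_\theta)=\int\frac{2U^2}{r}\big(yy_r+y_r\zeta_\theta-y_\theta\zeta_r\big).$$

Therefore

$$G\ge\int U^2\Big[\Big(y_r+\frac{\zeta_\theta}r\Big)^2+\Big(\zeta_r-\frac{y_\theta}r\Big)^2\Big]\ge0 .\qquad∎$$

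Now let $v$ solve (2) and have mean zero in $\theta$. Testing (2) with $v$ gives $\mathcal Q(v)=2D(U\operatorname{Re}v)$. Expand

$$\operatorname{Re}v=P\sum_{m\ne0}\eta_m(r,z)e^{im\theta}.$$

By Lemma 10, (17) and Parseval's identity in $\theta$,

$$\begin{aligned}0&\ge\int\frac{EU}P(\operatorname{Re}v)^2-2D(U\operatorname{Re}v)\\&=2\pi\iint UP\,U'P'\sum_{m\ne0}\Big[w_1\big(|\eta_m|^2+|\eta_m'|^2\big)-2w_m\operatorname{Re}\big(\eta_m\overline{\eta_m'}\big)\Big]d\nu\,d\nu' .\end{aligned}$$

By (16), each bracket is nonnegative, so each vanishes almost everywhere. This forces $\eta_m=0$ for $|m|\ge2$, and it forces $\eta_{\pm1}$ to be constant. Thus $\operatorname{Re}v$ is a linear combination of $\partial_1U$ and $\partial_2U$.

Subtract from $v$ the corresponding combination of the two middle functions in (3). The remainder is a solution $if$ of (2), with $f\in X$ of mean zero in $\theta$. Then $0=\mathcal Q(if)=\langle f,Hf\rangle$, so $f\in\mathbb RU$. Having mean zero, $f$ vanishes. This completes the proof of Theorem 1(b). ∎

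## 6. Proof of Corollary 2

For $b>0$ the space $X$ does not depend on $b$. Let $X_{\rm sym}$ be its subspace of even axisymmetric functions. The map

$$(f,b,\lambda)\mapsto(H_{b/2}+\lambda)f-(w*f^2)f$$

is a continuous polynomial from $X_{\rm sym}\times\mathbb R^2$ to $X_{\rm sym}^*$. Its derivative in $f$ at $U_{b,\lambda}$ is $L_+$, a compact perturbation of the isomorphism $H_{b/2}+\lambda$. By Section 5.1 it is injective, hence invertible. The analytic implicit function theorem gives a locally unique analytic branch of solutions through $U_{b,\lambda}$.

To identify this branch with the ground states, it suffices to show that $U_{b,\lambda}$ is continuous in $X$. Let $(b_n,\lambda_n)\to(b,\lambda)$. The ratio of the corresponding forms $T+\lambda\|\cdot\|_2^2$ tends to $1$ uniformly on $X\setminus\{0\}$. So $U_n=U_{b_n,\lambda_n}$ is a minimizing sequence for the limiting $J_\lambda$, and

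$$D(U_n^2)=4e(b_n,\lambda_n)\to4e(b,\lambda).$$

By Step 2 of the proof of Proposition 6, every subsequence has a further subsequence converging weakly to a nonnegative even ground state. By Theorem 1(a), the limit is $U_{b,\lambda}$. The norms $(T+\lambda\|\cdot\|_2^2)^{1/2}$ converge, so the convergence is strong. This proves analyticity.

The formula for $\partial_be$ follows by differentiating the action

$$\tfrac12\big(T(U)+\lambda\|U\|_2^2\big)-\tfrac14D(U^2)$$

along the branch, since $U$ is a critical point.

Finally, $f=\partial_\lambda U$ is even and solves $L_+f=-U$. By Theorem 1(c), $\partial_\lambda\|U\|_2^2=2\langle U,f\rangle\ge0$. If this derivative vanished, then $f\perp U$ and $\langle f,L_+f\rangle=0$. Proposition 9 would give $f=0$, contradicting $L_+f=-U$. ∎
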